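\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Br}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Adv}{\textsc{Advance}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Smoothed analysis of policy iteration on deterministic games]{Smoothed analysis of policy iteration on deterministic games: a near-quadratic bound, and a counter-example for Howard's rule}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a policy-iteration algorithm for deterministic two-player discounted and mean-payoff games with $n$ states and $m$ edges, on any graph. If the weights are perturbed by Gaussians of standard deviation $1/\phi$, it makes $\tilde O(n^2\phi)$ switches and $\tilde O(mn^2\phi)$ arithmetic operations in expectation. Earlier smoothed analyses of policy iteration give much larger polynomials. The algorithm follows the optimal policies as the discount factor grows, and our count of how often these policies change is tight up to logarithmic factors.

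We then show that Howard's rule admits no polynomial smoothed bound. It can need $2^{n^{\Omega(1)}}$ iterations with high probability, even on deterministic one-player games, and even if the noise has standard deviation $1$. This answers a question of Loff and Skomra.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Discounted and mean-payoff games}
In a deterministic game, players Max and Min move a token forever along the weighted edges of a directed graph. The owner of the current vertex chooses the next edge. Max receives from Min either the discounted sum of the weights or their long-run average. In both cases the players have optimal \emph{policies}, which fix one outgoing edge at each vertex \cite{Sha53,LL69}.

Policy iteration looks for these policies by evaluating the current choice and switching to edges that look better. The standard version is Howard's rule \cite{How60}, which switches every vertex to its best-looking edge. It is fast in practice but exponential in the worst case, for two players \cite{Fri11} and, as Zhong and Ye recently proved, for one \cite{ZY26}.

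\subsection{Smoothed analysis}
Smoothed analysis \cite{ST04} measures the running time after a random perturbation of the input. Loff and Skomra \cite{LS24} combined policy iteration with an increasing discount factor. They proved that on \emph{ergodic} graphs, where the mean-payoff value never depends on the initial state, this takes $\tilde O(n^4m^5\phi^2\eps^{-3})$ switches with probability $1-\eps$. Here $1/\phi$ is the standard deviation of the noise.

Ergodicity was removed by Loff and Skomra \cite{LS26} and, independently, by Asadi, Chatterjee and Luo \cite{ACL26}. The latter also obtained a polynomial bound in expectation. Their tail estimate for the relevant value of $1/(1-\gamma)$ has scale $m^2n^2\phi$. Inserted in the iteration bound for a fixed discount factor $\gamma$ \cite{HMZ13}, this gives about $m^3n^2\phi$ iterations, each of which solves a one-player game. We prove the following.

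\begin{theorem}[main theorem]\label{thm:main}
There is a policy-iteration algorithm for deterministic two-player games on arbitrary graphs, with mean payoff or with any discount factor fixed in advance, that has the following guarantee. Suppose that weights in $[-1,1]$ are perturbed by independent Gaussians of mean $0$ and standard deviation $1/\phi\le 1$. Then the algorithm almost surely finds optimal policies, and in expectation it makes
\[
O\bigl(n^2\phi\log^2(n\phi)\bigr)\ \text{switches}\qquad\text{and}\qquad O\bigl(mn^2\phi\log^3(n\phi)\bigr)\ \text{arithmetic operations.}
\]
\end{theorem}

A switch changes the edge of a single vertex, and operations are counted in the real model of computation. The same algorithm handles general distributions.

\begin{theorem}[generalization]\label{thm:general}
Suppose that the weights $r_e$ are independent with densities bounded by $\phi$, and that $\Phi=\max\{1,\phi\,(\E\|r\|_\infty^2)^{1/2}\}$ is finite. Then in expectation the algorithm makes $O(mn\Phi\log(m\Phi))$ switches and $O(m^2n\Phi\log^2(m\Phi))$ arithmetic operations.
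\end{theorem}

For weights in $[-1,1]$ we have $\Phi\le\max\{1,\phi\}$. In the general model of \cite{LS24}, with means in $[-1,1]$ and variances at most $1/\phi^2$, we have $\Phi\le\phi+\sqrt m$.

\subsection{Howard's rule}
All of these algorithms steer the discount factor, which the usual algorithm does not do. One would most like a polynomial smoothed bound for Howard's rule itself. Christ and Yannakakis \cite{CY23} ruled this out for \emph{stochastic} one-player games. The deterministic case was left open in \cite[Section~7]{LS24}, where a counter-example was asked for, possibly with two players. We give one with a single player.

\begin{theorem}[lower bound]\label{thm:howard}
There is a constant $c>0$ such that, for every large $n$ and every $\phi\ge1$, there are an ergodic deterministic one-player game with $n$ states and weights in $[-1,1]$, and an initial policy, with the following property. If the weights are perturbed by independent Gaussians of mean $0$ and standard deviation $1/\phi$, then with probability at least $1-n^{-c}$ Howard's rule makes at least $2^{n^c}$ iterations. This holds simultaneously for the mean payoff and for all discount factors $\gamma\ge1-2^{-n^2}$.
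\end{theorem}

\subsection{Previous approaches and our approach}
The policy-iteration analyses in \cite{LS24,LS26,ACL26} show that the optimal policies stop changing at a moderate discount factor, and then use worst-case bounds for that factor. We instead count the \emph{breakpoints}, the discount factors at which the optimal policies change. At a breakpoint, some weight $r_e$ equals a threshold $Z_e(\gamma)$ that does not depend on $r_e$. So the expected number of breakpoints is an integral of $|Z_e'|$. This derivative can be huge, but in a deterministic game it is moderate wherever $Z_e$ itself is moderate. A bisection procedure then crosses each breakpoint at logarithmic cost.

The lower bound faces an obstacle that is absent from the stochastic case. The example of \cite{CY23} survives \emph{every} perturbation of inverse-polynomial size. No deterministic one-player mean-payoff example can do this: some such perturbation rounds the weights to $O(\log n)$ bits, and Howard's rule is then polynomial \cite{ZY26}. A long run has to pass through exponentially many cycles of increasing mean weight, and the tiny differences between them depend on the noise.

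Our game therefore makes Howard's rule \emph{search} for such differences. We first show that the rule can robustly execute any program that compares weights of cycles, provided that each call of the program outputs a heavier cycle than the last. We then write a program whose $s$-th call gains at most $\mathrm{poly}/s$. Slow progress buys time for a brute-force search for smaller differences, and smaller differences allow slower progress.

\subsection{Related work}
The worst-case complexity of mean-payoff games changed this year. A quasipolynomial algorithm appears in \cite{Ope26}. The preprint \cite{SP26}, building on a further result of OpenAI, gives a strongly polynomial bound of $O(m+n^{181})$ operations. The interest of smoothed analysis thus lies in small exponents and in the algorithms that are actually used. Value iteration is analyzed in \cite{LS26}.

Several of our ingredients come from earlier work. The thresholds $Z_e$ and the increasing discount factor are from \cite{LS24}. Tail bounds for the last breakpoint on arbitrary graphs are due to \cite{ACL26,LS26}, and an expansion like Lemma~\ref{lem:expansion} is in \cite{ACL26}. We reprove both in the form we need. Following optimal policies in the discount factor is classical for one player \cite{Sma66,HDK85}. Our count is a Kac--Rice argument, close in spirit to \cite{BCMRR15}, and its Gaussian refinement is related to anti-concentration of Gaussian maxima \cite{CCK15}.

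In the lower bound, the clock descends from Friedmann's deceleration lane \cite{Fri11}. Fearnley and Savani \cite{FS16} made all-switches policy iteration evaluate circuits in two-player games. Two cycles that take turns appear in \cite{ZY26}. The search uses differencing \cite{KK82} and a second-moment argument for subset sums, as in \cite{KKLO86}.

\subsection{Outline of the paper}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:break} counts breakpoints, and Section~\ref{sec:algo} proves Theorems~\ref{thm:main} and~\ref{thm:general}. Section~\ref{sec:sim} shows how Howard's rule executes programs, Section~\ref{sec:program} describes our program, and Section~\ref{sec:lower} proves Theorem~\ref{thm:howard}. The last three do not depend on Sections~\ref{sec:break} and~\ref{sec:algo}.

\section{Deterministic games}\label{sec:prelim}

A game is played on a digraph $G$ with $n\ge2$ vertices and $m$ edges, with no multiple edges and no sinks. We write $W=\|r\|_\infty$. A \emph{pair} (of policies) $\pi$ selects one outgoing edge at every vertex. If $a_0,a_1,\dots$ are the weights met from $i$ under $\pi$, we put $V_i^\pi(\gamma)=\sum_t\gamma^ta_t$ for $\gamma\in[0,1)$. We call $1/(1-\gamma)$ the \emph{horizon} of $\gamma$.

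By Shapley's theorem \cite{Sha53}, the value $V(\gamma)$ is the unique solution of
\begin{equation}\label{eq:shapley}
V_i=\max_{(i,j)}\{r_{ij}+\gamma V_j\}\quad\text{for $i$ of Max},\qquad V_i=\min_{(i,j)}\{r_{ij}+\gamma V_j\}\quad\text{for $i$ of Min},
\end{equation}
and a pair is optimal if and only if its edges attain these extrema. The \emph{slack} of $(i,j)$ under $\pi$ is $\pm(V_i^\pi-\gamma V_j^\pi-r_{ij})$, with sign $+$ when $i$ belongs to Max. An edge is \emph{improving} if its slack is negative. A pair is optimal if and only if it has no improving edge.

\begin{lemma}\label{lem:expansion}
Let $g_i$ be the mean weight of the cycle reached from $i$ under $\pi$, and write $V_i^\pi(\gamma)=g_i/(1-\gamma)+U_i(\gamma)$. There is a number $h_i$ such that
\[
|U_i|\le2nW,\qquad(1-\gamma)|U_i'|\le4nW,\qquad|U_i-h_i|\le4n^2W(1-\gamma).
\]
Here $W$ may be replaced by the largest absolute weight used by $\pi$.
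\end{lemma}
\begin{proof}
Let $S_t=\sum_{s\le t}(a_s-g_i)$. A full turn of the cycle contributes zero, so $S_t$ depends only on the $t$-th vertex of the play, and $|S_t|\le2nW$. Summation by parts gives $U_i=(1-\gamma)\sum_t\gamma^tS_t$, and the first two bounds follow. Let $h_i$ be the mean of $S_t$ over the cycle. The same argument, applied to $(S_t)$ in place of $(a_t)$, gives $|\sum_t\gamma^t(S_t-h_i)|\le4n^2W$.
\end{proof}

The \emph{gain} $g$ and the \emph{bias} $h$ are linear in the weights used by $\pi$, and $h_i=r_{ij}-g_j+h_j$ on the edges of $\pi$. For any two vertices $i,j$, the lemma gives
\begin{equation}\label{eq:Z}
Z^\pi_{ij}(\gamma):=V_i^\pi-\gamma V_j^\pi=\frac{g_i-g_j}{1-\gamma}+Y(\gamma),\qquad|Y|\le5nW,\quad|Y(\gamma)-Y(1)|\le10n^2W(1-\gamma),
\end{equation}
where $Y=g_j+U_i-\gamma U_j$ and $Y(1)$ denotes its limit. Also $(1-\gamma)|Y'|\le10nW$. Differentiating \eqref{eq:Z}, we obtain the inequality on which our upper bounds rest:
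\begin{equation}\label{eq:key}
\bigl|(1-\gamma)(Z_{ij}^\pi)'(\gamma)-Z^\pi_{ij}(\gamma)\bigr|\le15nW.
\end{equation}

The \emph{score} of an edge $(i,j)$ under $\pi$ is $(g_j,\ r_{ij}-g_j+h_j)$. Scores are ordered lexicographically. By Lemma~\ref{lem:expansion},
\begin{equation}\label{eq:score}
r_{ij}+\gamma V_j^\pi=\frac{g_j}{1-\gamma}+(r_{ij}-g_j+h_j)+O\bigl(n^2W(1-\gamma)\bigr).
\end{equation}
We say that $\pi$ passes the \emph{mean-payoff test} if every vertex uses an edge whose score is best for its owner. By \eqref{eq:score}, a pair that is optimal for all $\gamma$ near $1$ passes the test. A pair that passes it is optimal in the mean-payoff game, and $g$ is the value. Indeed, if Min follows $\pi$, then $g$ never increases along the play, and once it is constant the inequalities $r_{ij}-g_j\le h_i-h_j$ telescope. The argument for Max is symmetric.

In a one-player game all vertices belong to Max. In one iteration of \emph{Howard's rule}, every vertex moves to an edge that maximizes $r_{ij}+\gamma V_j^\pi$ in the discounted case, or the score in the mean-payoff case. It keeps its current edge if that edge is a maximizer.

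\section{Counting breakpoints}\label{sec:break}

Here and in Section~\ref{sec:algo}, the weights are as in Theorem~\ref{thm:general}, with densities $f_e\le\phi$. The \emph{Gaussian model} of Theorem~\ref{thm:main} is a special case, with $\Phi=O(\phi\sqrt{\log m})$.

\subsection{Thresholds}
A \emph{breakpoint} is a discount factor at which the optimal pair is not unique. By continuity, the optimal pair is constant on any interval without breakpoints.

Consider an edge $e=(i,j)$ that is not the only edge leaving $i$. Let $V^{-e}$ be the value of the game $G-e$, let $W_e$ be the largest absolute weight in that game, and put
\[
Z_e(\gamma)=V_i^{-e}(\gamma)-\gamma V_j^{-e}(\gamma).
\]
This function does not depend on $r_e$. It is continuous and consists of finitely many pieces of the form $Z_{ij}^\pi$, so it satisfies \eqref{eq:key} with $W_e$ in place of $W$.

\begin{lemma}\label{lem:threshold}
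Let $i$ belong to Max. If $r_e>Z_e(\gamma)$, then every optimal pair uses $e$. Otherwise $V=V^{-e}$, and $e$ has slack $|r_e-Z_e(\gamma)|$ under every optimal pair. The same holds for Min with the inequality reversed. The breakpoints are exactly the solutions of the equations $Z_e(\gamma)=r_e$.
\end{lemma}
\begin{proof}
The vector $V^{-e}$ solves \eqref{eq:shapley} for $G$ if and only if $r_e\le Z_e$. If an optimal pair avoids $e$, then $V$ solves \eqref{eq:shapley} for $G-e$, so $V=V^{-e}$. Consequently, $e$ ties with another edge for the maximum at $i$ if and only if $r_e=Z_e$.
\end{proof}

In particular, a fixed $\gamma$ is almost surely not a breakpoint, and the number $\Br$ of breakpoints is almost surely finite. Let $K^*$ be the horizon of the last breakpoint, or $1$ if there is none.

\subsection{The last breakpoint}
Put $\Lambda=26mn^3\Phi$. The next lemma is a variant of results in \cite{ACL26,LS26}.

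\begin{lemma}\label{lem:tail}
For $K\ge\Lambda$ we have $\Prob(K^*>K)\le2(\Lambda/K)^{2/3}$.
\end{lemma}
\begin{proof}
Almost surely, distinct cycles have distinct means. Let $\pi$ be the pair that is optimal near $\gamma=1$, with gain $g$. Let $\alpha$ be the least limiting slack, as $\gamma\to1$, of an unused edge $(i,j)$ with $g_i=g_j$. Let $\delta$ be the least nonzero difference between two gains. Empty minima are infinite.

By Lemma~\ref{lem:threshold}, the limiting slack of $e$ is $|r_e-\lim_{\gamma\to1}Z_e(\gamma)|$. Hence $\Prob(\alpha\le x)\le2m\phi x$.

Suppose that $\delta\le x$. Then there are a vertex $v$ and an edge $e$ on a cycle of $\pi$, leaving a vertex $z$, with $g_v<g_z\le g_v+x$. View the mean-payoff values $\lambda_v(y),\lambda_z(y)$ as continuous nondecreasing functions of $y=r_e$. If Min follows $\pi$, the play from $v$ visits only vertices of gain at most $g_v$, so it avoids $e$. Raising $r_e$ therefore does not change $\lambda_v$. Thus $g_v=\beta:=\lim_{y\to\infty}\lambda_v(y)$, and $\beta$ depends only on the other weights.

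The function $\lambda_z$ always equals the mean of some cycle. Near $y=r_e$ this is the cycle of $\pi$ through $e$, so $\lambda_z'(r_e)\ge1/n$. By monotonicity, the set of $y$ with $\lambda_z(y)\in[\beta,\beta+x]$ and $\lambda_z'(y)\ge1/n$ has measure at most $nx$. Summing over $v$ and $e$ gives $\Prob(\delta\le x)\le mn^2\phi x$.

By \eqref{eq:Z}, every unused edge has positive slack under $\pi$ once the horizon exceeds both $10n^2W/\alpha$ and $6nW/\delta$. The event $W>s(\E W^2)^{1/2}$ has probability at most $s^{-2}$. Therefore $\Prob(K^*>K)\le s^{-2}+s\Lambda/K$, and we take $s=(K/\Lambda)^{1/3}$.
\end{proof}

\subsection{The expected number of breakpoints}
Let $\Br(K)$ be the number of breakpoints of horizon greater than $K$, and put $K_0=\Lambda(mn\Phi)^3$.

\begin{theorem}\label{thm:count}
We have $\E\Br=O(mn\Phi\log(m\Phi))$, and in the Gaussian model $\E\Br=O(n^2\phi\log^2(n\phi))$. Moreover, $\E\Br(K)=O((K_0/K)^{1/3})$ for $K\ge K_0$.
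\end{theorem}
\begin{proof}
Fix $e$ and condition on the other weights. If $|r_e|>15nW_e$, then by \eqref{eq:key} the function $Z_e$ can cross the level $r_e$ in one direction only. So $Z_e(\gamma)=r_e$ has at most one solution. Call the solutions \emph{ordinary} if $|r_e|\le15nW_e$. By a change of variables on each monotone piece of $Z_e$, and by \eqref{eq:key}, the expected number of ordinary solutions in an interval $I$ is
\begin{equation}\label{eq:rice}
\int_If_e(Z_e(\gamma))\,|Z_e'(\gamma)|\,\mathbf 1_{|Z_e(\gamma)|\le15nW_e}\,d\gamma\ \le\ 30nW_e\int_If_e(Z_e(\gamma))\,\frac{d\gamma}{1-\gamma}.
\end{equation}

\emph{Large horizons.} Let $K\ge K_0$, and let $K_e^*$ be the quantity $K^*$ for $G-e$. We use \eqref{eq:rice}, the Cauchy--Schwarz inequality, and Lemma~\ref{lem:tail} for $G-e$. The expected number of ordinary solutions with horizon in $(K,K_e^*]$ is at most
\[
30n\phi\,\E\bigl[W_e\log^+(K_e^*/K)\bigr]=O\bigl(n\Phi(\Lambda/K)^{1/3}\bigr).
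\]
Beyond $K_e^*$, the function $Z_e$ is a single $Z_{ij}^\pi$. Let $a,b$ be the lengths of the cycles reached from $i,j$. Then $(1-\gamma^a)(1-\gamma^b)(Z_e-r_e)$ is a polynomial of degree at most $2n$, almost surely nonzero. So at most $2n+1$ solutions of horizon greater than $K$ remain uncounted, and they exist only if $K^*>K$. Applying Lemma~\ref{lem:tail} again and summing over $e$ gives
$\E\Br(K)=O(mn\Phi(\Lambda/K)^{1/3})=O((K_0/K)^{1/3})$.

\emph{Small horizons.} By \eqref{eq:rice} and the preceding bound,
\begin{equation}\label{eq:head}
\E\Br\le O(m)+30n\log K_0\cdot\sup_\gamma\sum_e\E\bigl[W_ef_e(Z_e(\gamma))\bigr].
\end{equation}
The sum is at most $m\Phi$, which proves the general bound.

Now consider the Gaussian model. Let $\psi$ be the standard normal density and $\Psi(x)=\int_x^\infty\psi$. The Mills ratio inequality gives $\psi(x)\le(1+\max\{x,0\})\Psi(x)$. With $A=\sqrt{2\log m}$, it follows that $\psi(x)\le(1+A)\Psi(x)+1/m$ for every $x$. Hence, for an edge of Max,
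\[
\E\bigl[W_ef_e(Z_e)\bigr]\le\phi(1+A)\,\E\bigl[W\,\mathbf 1_{r_e>Z_e}\bigr]+\Phi/m,
\]
and symmetrically for Min. By Lemma~\ref{lem:threshold}, the events in these indicators are disjoint for edges leaving the same vertex. So the sum in \eqref{eq:head} is $O(n\Phi\sqrt{\log m})=O(n\phi\log n)$.
\end{proof}

\subsection{Tightness}
The next example folds a signal repeatedly, much like the example with exponentially many breakpoints in \cite[Section~3.2]{LS24}. We stop folding at the level of the noise.

\begin{proposition}\label{prop:tight}
For large $n$ and $\log^2n\le\phi\le2^{n/20}$, there is an $n$-state game with $O(n)$ edges such that, in the Gaussian model, $\Br=\Omega(n^2\phi/\sqrt{\log n})$ with high probability.
\end{proposition}
\begin{proof}
Let $q=\lfloor n/20\rfloor$. With high probability all perturbations are at most $\nu=\sqrt{6\log n}/\phi$ in absolute value. We consider $\gamma\in[2^{-1/q},1)$. We build vertices $x_k,y_k$ such that $D_k=V_{x_k}-V_{y_k}$ is alternately at most $-A_k$ and at least $A_k$ at $2^k+1$ successive points. Unspecified weights are zero.

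From $x_0$ and $y_0$, draw paths of $3q$ edges to a common loop. The first path has $q$ weights $-1$ followed by $2q$ weights $1$. Up to an error $6q\nu$, the function $D_0$ is at most $-q/(8\ln2)$ at $\gamma=2^{-1/q}$ and tends to $q$ at $1$. So we can take $A_0=q/10$.

Given $x_k,y_k$, add a vertex of Max and a vertex of Min, each with edges to $x_k$ and $y_k$. Join $x_{k+1}$ to the former and $y_{k+1}$ to the latter by paths of $\ell=\lceil A_k\rceil$ edges. Give each edge of the first path the weight $-A_k/(2\ell)$. Up to an error $(2\ell+2)\nu$,
\[
D_{k+1}=\gamma^{\ell+1}|D_k|-\frac{A_k}{2\ell}(1+\gamma+\dots+\gamma^{\ell-1}).
\]
Evaluate this at the chosen points for $D_k$ and at zeros of $D_k$ between them. Since $\gamma\ge1-1/q$, we can take
\[
A_{k+1}=(1-\eps_k)A_k/2,\qquad\eps_k=2(A_k+2)(1/q+2\nu/A_k).
\]
Stop at the first $k$ with $A_k<100\nu$. This takes at most $\log_2(q/\nu)$ steps. Each $\eps_k$ used is at most $1/2$, and their sum is $O(1)$. So at the end $A_k\ge25\nu$ and $2^k=\Omega(q/\nu)$.

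Finally add $q$ vertices of Max with edges to $x_k$ and $y_k$. Each of them changes its optimal edge at least $2^k$ times. Their weights are independent, so almost surely they do so at different points. We have used at most $12q$ vertices, and we pad to $n$.
\end{proof}

\section{An algorithm that follows the breakpoints}\label{sec:algo}

The procedure $\Adv(\pi,a,b)$ receives a pair that is optimal at $a$, and returns a pair that is optimal at $b$.
\begin{enumerate}
\item If $\pi$ has no improving edge at $b$, return $\pi$.
\item If $\pi$ has exactly one improving edge at $b$, and switching to it gives a pair with no improving edge at $b$, make this switch and return the new pair.
\item Otherwise let $c=(a+b)/2$ and return $\Adv(\Adv(\pi,a,c),c,b)$.
\end{enumerate}

Let $\bar\gamma$ be the target discount factor, with $\bar\gamma=1$ for the mean payoff. The algorithm starts from the pair that is optimal at $\gamma=0$, in which every vertex takes its best weight. In \emph{epoch} $k=0,1,\dots$ it sets
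\[
\pi\gets\Adv\bigl(\pi,\ 1-2^{-k},\ \min\{1-2^{-k-1},\bar\gamma\}\bigr).
\]
After each epoch it stops if $\pi$ has no improving edge at $\bar\gamma$ or, for $\bar\gamma=1$, if $\pi$ passes the mean-payoff test.

The output is optimal by Section~\ref{sec:prelim}. Each of $V^\pi(\gamma)$, $g$ and $h$ is computed in $O(n)$ operations, by treating the cycles first and then substituting backwards. So each test, and each call apart from its recursion, costs $O(m)$ operations.

\begin{lemma}\label{lem:split}
Fix $a<b$ with $b-a\le2^{-d}$ and $1/(1-b)\le K$, and let $\pi$ be optimal at $a$. Then $\Adv(\pi,a,b)$ reaches step~(3) with probability $O(m^2\Phi^2K^64^{-d})$.
\end{lemma}
\begin{proof}
Let $W_\pi$ be the largest absolute weight used by $\pi$. Between $a$ and $b$, each slack under $\pi$ changes by at most $\eps=3W_\pi K^22^{-d}$.

Suppose that at most one unused edge has slack at most $3K\eps$ at $a$. At $b$, the other unused edges have slack greater than $2K\eps$. If the exceptional edge $(i,j)$ is improving at $b$, its slack is at least $-\eps$. Switching to it moves all values in the same direction, by at most $K\eps$, and the largest move is at $i$. Hence neither the abandoned edge nor any other unused edge becomes improving, and step~(3) is not reached.

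If two edges $e,f$ are unused, then $V(a)$ is the value of $G-\{e,f\}$, and $W_\pi$ is at most the largest absolute weight in that game. Condition on the weights of that game. For both slacks to be at most $3K\eps$, the independent weights $r_e,r_f$ must lie in two prescribed intervals. This has probability at most $\E(18\phi WK^32^{-d})^2$. Summing over $e,f$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:general}]
Almost surely, no endpoint of an interval of the recursion is a breakpoint. A call that gets past step~(1) has a breakpoint inside its interval. The calls that return at step~(2) have intervals with disjoint interiors. So there are at most $\Br$ switches.

Let $\Br_k$ be the number of breakpoints with horizon in $(2^k,2^{k+1})$. At depth $d$ of epoch $k$ there are $2^d$ possible intervals. At most $\Br_k$ of them are split. By Lemma~\ref{lem:split}, the expected number that are split is also $O(m^2\Phi^22^{6k-d})$. Use the first bound for $d\le7k+2\log_2(m\Phi)$ and the second for larger $d$. The expected number of splits in epoch $k$ is then
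\[
O\bigl((k+\log(m\Phi))\,\E\Br_k+2^{-k}\bigr).
\]
By the tail estimate in Theorem~\ref{thm:count}, the sum over $k$ is $O((1+\E\Br)\log(m\Phi))$.

The algorithm stops once it has passed the last breakpoint. So there are at most $2+\log_2K^*$ epochs, which is $O(\log(m\Phi))$ in expectation by Lemma~\ref{lem:tail}. The number of calls is the number of epochs plus twice the number of splits. Theorem~\ref{thm:count} now gives both results.
\end{proof}

\section{Howard's rule executes programs}\label{sec:sim}

From now on there is one player, and until Section~\ref{sec:lower} we consider the mean payoff. Our graph consists of two isomorphic \emph{units}. While one unit holds the best cycle, the other computes a slightly better one, and then they exchange roles. We describe one unit, and use primes for the other.

\subsection{Rings and programs}
Fix integers $M\ge1$ and $P\ge10$, and put
\[
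D=P+3,\qquad H=100P,\qquad\kappa=\frac1{10(M+D)}.
\]
The weight of each edge is the sum of a \emph{coarse weight} in $\kappa\mathbb Z$ and a small \emph{fine weight} $w_e$.

The \emph{ring} of a unit has vertices $u_0,\dots,u_M$ and an edge $u_M\to u_0$. We call $u_0$ the \emph{hub}. For each $i\in[M]$ and $c\in\{0,1\}$, the ring also has a \emph{line}
\[
u_{i-1}\to p_D\to\dots\to p_1\to u_i
\]
on $D$ private vertices, whose \emph{head} is $p_D$. A \emph{configuration} $y\in\{0,1\}^M$ selects the lines $(i,y_i)$. It determines a \emph{ring cycle} $C_y$ of length $L=M(D+1)+1$. Let $X(y)$ be the total fine weight of $C_y$.

Add two vertices $z$ and $q$, edges $u_M\to z$ and $q\to u_0$, and a \emph{reference path} of $L+1$ edges from $q$ to $z$. All edges so far have coarse weight zero. Put
\[
\theta=w(\text{reference path})-w(q,u_0)-w(u_M,z)+w(u_M,u_0).
\]
A \emph{tie} is an equality $X(y)=\theta$ or $X(y)=X'(y')$, in either unit.

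\begin{definition}
A \emph{program} is a Boolean circuit that maps a configuration $y'$ of one unit to a configuration of the other. It may contain \emph{queries}. A query takes a configuration $y$ of the second unit and returns the two bits $[X(y)>\theta]$ and $[X(y)>X'(y')]$.
\end{definition}

Starting from $y_0$ in the first unit, repeated calls of a program produce configurations $y_1,y_2,\dots$ in alternating units. Let $G_s$ be the fine weight of the cycle given by $y_s$. Let $G_{-1}$ be the fine weight of the cycle given by the zero configuration of the second unit.

\begin{proposition}\label{prop:sim}
Given $y_0$ and a program of size $T\ge M$, one can choose $P$ and complete the two units to an ergodic graph with $n=T^{O(1)}$ vertices, coarse weights of absolute value at most $110n$, and an initial policy, so that the following holds. If $|w_e|\le1/(100n^2)$ for all $e$, there is no tie, and $G_{-1}<G_0<\dots<G_S$, then Howard's rule makes at least $S$ iterations.
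\end{proposition}

\subsection{The remaining edges}
In the rest of this section, the weights that we specify are coarse weights.

\emph{Hold edges.} Every line vertex $p_k$ has an edge to the hub of weight $-7+k\kappa$.

\emph{The clock.} There are \emph{timers} $d_0,\dots,d_P$. The only edge of $d_0$ goes to $u_0'$ and has weight $-H$. For $t\ge1$, the timer $d_t$ has an edge to $d_{t-1}$ of weight $0$ and an edge to $u_0$ of weight $-H+t$.

An \emph{exit} $(t;x)$ is an edge to $d_t$ of weight $x$. For $t\ge2$ and $x<x'$, an exit $(t;x,x')$ is an edge of weight $0$ to a private \emph{relay}. The relay has an edge to $d_{t-1}$ of weight $x$ and an edge to $d_t$ of weight $x'$. The timers and relays form the \emph{clock}. All numbers $x,x'$ below lie in $[-85,10P]$.

\emph{The schedule.} \emph{Rounds} start at even times $t\ge4$, at least $4$ apart, and the last round starts at $P-3$. A round starting at $t$ occupies the times $t,t+1,t+2$. The other times in $\{0,\dots,P-1\}$ are \emph{idle}. Each round but the last is declared \emph{positive} or \emph{negative}. The \emph{ports} are $v_i=u_i$ for $i<M$, and $v_M=z$. We add the following exits.
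\begin{enumerate}[label=(E\arabic*)]
\item For each idle time $\tau$, the port $v_i$ has the \emph{idle exit} $(\tau;\,10\tau+2-(M-i)\kappa)$. Each line vertex $p_k$ has the idle exit $(\tau;\,10\tau+2-(M+k)\kappa)$.
\item For each round $t$, the port $v_i$ has the exit $(t;\,10t-7,\,10t+10-(M-i)\kappa)$.
\item For each positive round $t$, the hub has the exit $(t+2;\,10t+15,\,10t+30)$ and $z$ has the exit $(t+2;\,10t+15)$. In a negative round these two exits are exchanged.
\end{enumerate}

\emph{Gates.} There are \emph{gates} in layers $3,\dots,P-3$. A gate of layer $t$ has the exit $(t-1;\,10t-115,\,10t)$ and some \emph{input edges}. In layer $3$, input edges go to heads of the other unit and have weight $-H-80$. In a layer $t>3$, they have weight $-100$ and go to gates of layer $t-1$. They may also go to $u_M$ or $q$ if a round starts at $t-4$.

Finally, each line has, for each round $t$, a \emph{control gate} in layer $t$. Every vertex of the line has an edge of weight $0$ to that gate. We choose the wiring of the gates in Section~\ref{sec:wiring}.

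\subsection{Comparing scores}
Edges with both ends outside the clocks have nonpositive weight. A passage through a clock has weight at most $10P-H+P$. Therefore:
\begin{enumerate}[label=(S)]
\item A walk with both ends outside the clocks has weight at most $0$. Its weight is at most $-80$ if it uses an exit or an input edge.
\end{enumerate}
A cycle with no exit, input edge or hold edge is a ring cycle. So every other cycle has coarse weight at most $-6$. Since $|w_e|\le1/(100n^2)\le\kappa/(10n)$, its mean is smaller than that of every ring cycle.

Howard's rule never creates a cycle whose mean is below the least current gain. Indeed, along a cycle of the new policy the old gain is nondecreasing, hence constant, and the inequalities $r_{ij}-g_j+h_j\ge h_i$ can be summed. Our initial policy will contain only ring cycles, so the same is true of all later policies.

Suppose that two edges leaving a vertex lead to the same ring cycle. Extend each of them along the policy up to the hub of that cycle. The second coordinate of each score is the bias of the hub plus the coarse weight of this path, up to an error $\kappa/5$. So \emph{if the two coarse weights differ, the larger one has the larger score}.

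\subsection{One phase}
A unit is \emph{closed at $y$ with depth $k$} if the policy contains $C_y$ and, on every unselected line, $p_1,\dots,p_k$ use ring edges while the other vertices use hold edges. Its clock is \emph{wound} if $d_1,\dots,d_P$ point to the hub, every relay points to its later timer, and $z$ does not point to $d_0$.

A policy \emph{starts a phase} if it satisfies two conditions. One unit, the \emph{holding} unit, is closed at some $y'$ with depth $2$. The other, the \emph{working} unit, is closed with a cycle of smaller weight, and its clock is wound. We count time $\tau$ in iterations from this policy. Unprimed names refer to the working unit.

The next four lemmas are proved by one induction on $\tau$. Its hypothesis includes that the cycle of the holding unit is the only cycle at the times $1,\dots,\min\{\tau,P-1\}$. This is verified in Lemma~\ref{lem:round}. So that cycle has strictly the largest mean at all times before $P$.

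\begin{lemma}\label{lem:hold}
At time $\tau\le P$ the holding unit is closed at $y'$ with depth $\tau+2$. If $\tau\ge2$, its clock is wound.
\end{lemma}
\begin{proof}
We compare coarse weights of paths to $u_0'$. By (S), an exit, an edge to a gate, or the edge to $z'$ either gives at most $-80$ or leads to a smaller gain. Since $\tau+2<D$, the head of an unselected line uses its hold edge and gives a negative weight. So the vertices of the cycle keep their edges.

Consider an unselected line, and let $k$ be the current depth. The ring edge gives $0$ to $p_1,\dots,p_{k+1}$. At each further vertex it is worse than the hold edge by $\kappa$. So the depth grows by one.

A timer $d_t'$ with $t\ge1$ gets $-H+t$ by going to its hub. Through $d_{t-1}'$ it gets at most $-H+t-1$, by (S), or a smaller gain. So these timers point to the hub from time $1$ on. From then on every relay prefers its later timer, and $z'$ prefers $d_1'$ to $d_0'$.
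\end{proof}

The \emph{level} of a vertex of the working unit is $H$ plus the coarse weight of its policy path to $u_0'$. It is $-\infty$ if the vertex leads to another cycle. An edge \emph{offers} its weight plus the level of its endpoint. If a vertex has a unique highest offer and that offer is finite, the vertex takes it.

By Lemma~\ref{lem:hold}, an input edge of layer $3$ offers $-80$ if it goes to a selected head, and $-87+D\kappa<-86$ otherwise.

\begin{lemma}\label{lem:clock}
At time $\tau\le P-1$, every vertex of the working unit outside the clock has level at most $10\tau$. An exit $(t;x)$ offers $x$ if $\tau\ge t$. An exit $(t;x,x')$ offers $x$ if $\tau=t$ and $x'$ if $\tau>t$. For $\tau<t$ both offer less than $-50P$.
\end{lemma}
\begin{proof}
We maintain three properties, which hold at time $0$.
\begin{enumerate}[label=(\alph*)]
\item The timer $d_j$ points to $d_{j-1}$ for $1\le j\le\tau$, and to $u_0$ for $j>\tau$.
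\item The relay of $(t;x,x')$ points to $d_{t-1}$ if $\tau=t$, and to $d_t$ otherwise.
\item No vertex uses an idle exit of time $\tau$ or later.
\end{enumerate}
By (a), the timers $d_0,\dots,d_\tau$ have level $0$. With (b), this gives the stated offers for $\tau\ge t$. By inspection, these offers are at most $10\tau$, except for the idle exits of time $\tau$.

A policy path leaves the working unit by an input edge of layer $3$ or through $d_0$. In the second case, its last exit has $t\le\tau$. So (S) and (c) bound the level of its starting point by $10\tau$. In particular this bounds the level of $u_0$, so an exit with $t>\tau$ offers at most $10P-H+P+10\tau<-50P$.

It remains to pass to time $\tau+1$. For $1\le j\le\tau+1$, the timer $d_j$ is offered $0$ by $d_{j-1}$ and a negative amount by $u_0$. For $j>\tau+1$, both of its edges lead through $u_0$, and the direct one is better by $1$.

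A relay prefers $d_t$ when $\tau\le t-2$, since both of its edges then lead through $u_0$. It prefers $d_{t-1}$ when $\tau=t-1$, and $d_t$ again when $\tau\ge t$. Finally, (c) persists because the idle exits of time $0$ offer a positive amount.
\end{proof}

A vertex \emph{carries $1$} at time $t$ if its level is $10t$, and \emph{carries $0$} if its level is at most $10t-6$. For the purposes of layer $3$, a head of the holding unit carries $1$ if it is selected and $0$ otherwise.

\begin{lemma}\label{lem:gate}
A gate that does not use its exit at time $\tau$ has level at most $10\tau-80$. If the inputs of a gate of layer $t$ carry bits at time $t-1$, then the gate carries their NOR at time $t$.
\end{lemma}
\begin{proof}
The first claim follows from Lemma~\ref{lem:clock}. At time $t-1$, an input carrying $1$ offers $10t-110$, the exit offers $10t-115$, and an input carrying $0$ offers at most $10t-116$. So the gate takes its exit exactly when all inputs carry $0$. In that case its level at time $t$ is $10t$.
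\end{proof}

\begin{lemma}\label{lem:round}
The working unit contains no ring cycle at times $1,\dots,P-1$. Suppose that, at the start $t$ of a round, the control gates carry $0$ for the lines selected by $y$ and $1$ for the other lines.
\begin{enumerate}[label=(\roman*)]
\item If the round is positive, then at time $t+3$ the vertex $u_M$ carries $[X(y)>X'(y')]$ and $q$ carries $[X(y)>\theta]$. If it is negative, they carry the negations.
\item If it is the last round and $X(y)>X'(y')$, then at time $P$ the working unit is closed at $y$ with depth $2$.
\end{enumerate}
\end{lemma}

The wiring in Section~\ref{sec:wiring} ensures that the supposition holds, for some $y$, in every round.

\begin{proof}
At an idle time $\tau$, the new idle exits offer more than $10\tau+1$, and every other edge of a port or line vertex offers at most $10\tau$. So all ports and line vertices take these exits. This covers the time $t-1$.

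During the round, Lemmas~\ref{lem:clock} and~\ref{lem:gate} show that the control gates of other rounds have level at most $10t-40$. Those of this round have level at most $10t$. We follow the three steps.

\emph{Time $t$.} The port $v_i$ has level $10t-8-(M-i)\kappa$, and $p_k$ has level $10t-8-(M+k)\kappa$. The vertex $u_M$ has the level of $u_0$ or of $z$.

Each port takes its exit (E2), which offers $10t-7$. The vertex $u_M$ takes the edge to $z$. All vertices of an unselected line go to the control gate, which offers $10t$. On a selected line, the control gate offers at most $10t-80$ and hold edges offer less than $10t-14$. Each ring edge there beats the idle exit by at least $\kappa$. So all vertices of a selected line take ring edges.

\emph{Time $t+1$.} Now $u_i$, and the whole selected line ending at $u_i$, have level $10t+10-(M-i)\kappa$. The vertex $z$ has level $10t+10$. Unselected lines have level at most $10t$. Hold edges offer $10t+3+(k-M)\kappa$.

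So the selected lines, $u_M$ and $z$ keep their edges. Each $u_{i-1}$ moves to the selected head, which beats its exit by $\kappa$. On an unselected line, $p_1$ takes its ring edge and the other vertices take hold edges.

\emph{Time $t+2$.} The policy follows $C_y$ from $u_0$ to $u_M$, and then goes to $z$. All of this path has level $10t+10$. On an unselected line, $p_k$ has level $10t+3+k\kappa$ for $k\ge2$.

The two edges of $u_M$ make equal offers, so fine weights decide. The score of $u_M\to u_0$ exceeds that of $u_M\to z$ by $X(y)-Lg$, where $g=X'(y')/L$ is the current gain. The two edges of $q$ lead to $z$ by paths of $L+1$ edges each, and their scores differ by $X(y)-\theta$. So $u_M$ moves to $u_0$ if and only if $X(y)>X'(y')$. Likewise, $q$ chooses $u_0$ if and only if $X(y)>\theta$. Otherwise they lead to $z$.

If the round is not the last, then $u_0$ and $z$ take their exits (E3) in the same step. At time $t+3$ one of them has level $10t+30$ and the other has level $10t+15$. This proves (i).

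In the last round these exits are absent, and the path from $u_0$ to $u_M$ stays in place. On unselected lines $p_1,p_2$ use ring edges and the other vertices keep their hold edges. This proves (ii).

At each of the times $1,\dots,P-1$, either $u_0$ uses an exit or $u_M$ points to $z$. So there is no ring cycle in the working unit.
\end{proof}

\subsection{Wiring the gates}\label{sec:wiring}

\begin{proof}[Proof of Proposition~\ref{prop:sim}]
Represent each bit of the program by two signals, the bit and its negation. The heads of the holding unit supply the input in this form, as a layer numbered $2$. In this representation the program needs only AND, OR and copying. Each of these takes two layers of NOR gates, so we keep all signals in even layers.

Order the queries, and ask each of them in a positive round and then in a negative round. The control gate of the line $(i,c)$ holds the signal $[y_i\ne c]$. The answers are available at time $t+3$, and one negation brings them to the even layer $t+4$. The two rounds together supply both signals for each answer. The last round receives the output of the program. This needs $T^{O(1)}$ layers and gates, and determines $P$.

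By Lemmas~\ref{lem:hold}--\ref{lem:round}, if a phase starts with $y_s$ in the holding unit and $G_{s+1}>G_s$, then the policy at time $P$ starts a phase with $y_{s+1}$ and the roles exchanged.

In the initial policy, close the first unit at $y_0$ and the second at the zero configuration, both with depth $2$. Wind both clocks and let every gate use its exit. This policy has only ring cycles and starts a phase. So the rule makes at least $SP$ iterations.

Finally, every cycle of the graph meets a ring, and every ring vertex is reachable from every vertex. Hence the graph is ergodic.
\end{proof}

\section{A program that improves slowly}\label{sec:program}

Let $b$ be a large integer, and put
\[
B=b^2,\qquad J=b^4,\qquad\eta=b^{-7},\qquad N=\eta^{-2},\qquad R=b^{36}.
\]
We identify a configuration with the set of its bits equal to $1$. Each unit has $R$ \emph{unit bits}, $JNB(b+1)$ \emph{search bits}, and $b^{O(1)}$ \emph{memory bits}.

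In this section we measure fine weights in multiples of a small scale $\eps$, chosen in Section~\ref{sec:lower}. Put the weight $a_i$ on one edge of the line $(i,1)$. Here $a_i=1$ for a unit bit, $a_i=0$ for a memory bit, and the $a_i$ are independent standard Gaussians for the search bits. Put the weight $2$ on one edge of the reference path.

To these weights add an arbitrary fixed perturbation whose absolute values sum to at most $1/100$. Probabilities refer to the Gaussians $a_i$, and we assume that no tie occurs. For a set $c$ of bits let $x(c)=X(c)-X(\emptyset)$. This function is additive, and it is within $1/100$ of $\sum_{i\in c}a_i$.

\subsection{Subset sums in a window}
The search bits are divided among $J$ \emph{stages}. Each stage has $N$ \emph{blocks}, and each block has $B$ groups of $b+1$ bits. The \emph{candidates} of a block are the nonempty subsets of its groups, in the following order. For $\xi=1,2,\dots,2^{b+1}-1$, and for each group in turn, take the subset given by the binary digits of $\xi$.

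A candidate $c$ is a \emph{hit} for an interval $I$ of length $\ell$ if $x(c)\in I$. It is \emph{early} if it is among the first $4B/\ell$ candidates.

\begin{lemma}\label{lem:hit}
Let $I\subset[0,3]$ have length $\ell\in[2^{-b},2)$. A block has an early hit with probability $1-e^{-\Omega(b)}$. For any set $I'$ of measure at most $\beta\ell$, the probability that some early candidate has its weight in $I'$ is at most $2B\beta$.
\end{lemma}
\begin{proof}
Choose $k$ with $2/\ell\le2^k<4/\ell$. Then $1\le k\le b+1$ and $1\le(2^k-1)\ell\le4$. Let $Y$ count the hits among the nonempty subsets of the first $k$ bits of one group. These candidates are early.

Each $x(c)$ is Gaussian, with mean at most $1/100$ in absolute value and variance in $[1,k]$. Hence $\E Y=\Omega(k^{-1/2})$. For $c\ne c'$, the covariance matrix of $x(c),x(c')$ has determinant $|c||c'|-|c\cap c'|^2\ge1$. So their joint density is at most $1$, and $\E Y^2\le4+16$. Thus $\Prob(Y>0)\ge(\E Y)^2/\E Y^2=\Omega(1/b)$. The $b^2$ groups are independent, which proves the first claim.

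The second claim is a union bound, since each $x(c)$ has density at most $1/2$.
\end{proof}

\subsection{The search}
Stage $j$ starts with two \emph{probes} $\alpha,\beta$. These are configurations of weight below $\theta$ that use no bits of stage $j$ or later. Its \emph{window} $I_j$ is the open interval between $\theta-X(\alpha)$ and $\theta-X(\beta)$. Let $\ell_j$ be its length. The first probes are the empty set and one unit bit, so $I_1\subset(0.98,2.02)$ and $0.99\le\ell_1\le1.01$.

A candidate $c$ of stage $j$ is a hit for $I_j$ if and only if exactly one of $X(\alpha\cup c)$ and $X(\beta\cup c)$ exceeds $\theta$. So two queries test a candidate. A hit also reveals which probe corresponds to $\sup I_j$. Say that it is $\alpha$.

The stage finds the first hit in each of its $N$ blocks. If $c_1,c_2$ are the hits of the first two blocks, the next probes are $\alpha\cup c_1$ and $\alpha\cup c_2$. Therefore
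\begin{equation}\label{eq:window}
I_{j+1}\subset(0,\ell_j),\qquad\ell_{j+1}=|x(c_1)-x(c_2)|,\qquad\inf I_{j+1}=\sup I_j-\max\{x(c_1),x(c_2)\}.
\end{equation}
The search stops if a block has no hit or if stage $J$ is completed.

Call stage $j$ \emph{good} if all its blocks have early hits, $\ell_{j+1}\ge\eta\ell_j$, and $\inf I_{j+1}\ge\eta\ell_j$. Let $j^*$ be the first index with $\ell_{j^*}<2^{-b}$.

\begin{lemma}\label{lem:search}
With probability $1-O(1/b)$, the index $j^*$ exists, $j^*\le J$, and all stages before $j^*$ are good.
\end{lemma}
\begin{proof}
Condition on the stages before $j$, and suppose that $\ell_j\ge2^{-b}$. The window is now fixed, and the blocks of stage $j$ are independent of it and of each other.

Apply Lemma~\ref{lem:hit} to the part of the window within $\eta\ell_j$ of its upper end, for the first two blocks. Apply it also to the part within $\eta\ell_j$ of $x(c_1)$, for the second block. By \eqref{eq:window}, the stage fails to be good with probability at most $Ne^{-\Omega(b)}+8B\eta$. The sum over $J$ stages is $O(1/b)$.

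By the same lemma, with probability at least $1/2$ the first block has a hit and $x(c_1)$ is at distance at least $\ell_j/(16B)$ from both ends of $I_j$. In that case $\ell_{j+1}\le(1-1/(16B))\ell_j$, if the stage is completed. Let $\tilde\ell_j=\ell_j$ if stage $j$ is reached and $\ell_j\ge2^{-b}$, and let $\tilde\ell_j=0$ otherwise. Then $\E\tilde\ell_{j+1}\le(1-1/(32B))\E\tilde\ell_j$. By Markov's inequality,
\[
\Prob(\tilde\ell_J>0)\le2^{b+1}e^{-(J-1)/(32B)}=O(1/b).\qedhere
\]
\end{proof}

\subsection{The program}
\emph{Ruler} $0$ consists of the $R$ unit bits, taken as singletons. Ruler $j\ge1$ consists of the $N$ hits of stage $j$. All members of all rulers are pairwise disjoint.

The memory bits store, for both units, the position of the search, the probes, and the hits found so far. On input $y'$, with $G=X'(y')$, the program does the following.
\begin{enumerate}
\item It reads the memory from $y'$ and tests one more candidate in the working unit, unless that search has stopped. These queries have all memory bits equal to zero.
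\item It lets $y$ be the updated memory, with the records of the two units exchanged.
\item It goes through the members $c$ of the completed rulers of the working unit, starting with ruler $0$. If $X(y\cup c)<G$, it replaces $y$ by $y\cup c$. Otherwise it \emph{rejects} $c$ and records $y\cup c$.
\item It outputs the last configuration recorded, or $y$ if there is none.
\end{enumerate}
This is a circuit of size $b^{O(1)}$. Let $y_0$ consist of the initial memory and one unit bit. Then $G_{-1}\le0.01$ and $0.99\le G_0\le1.01$.

\begin{proposition}\label{prop:slow}
With probability $1-O(1/b)$, either there is a tie or $G_{-1}<G_0<\dots<G_{2^b}$.
\end{proposition}
\begin{proof}
The course of the search in a unit depends only on the weights of that unit. Assume the conclusion of Lemma~\ref{lem:search} for both units, and consider one of them.

Put $\ell_{-1}=\ell_0=3$. The sequence $\ell_j$ is nonincreasing, and $\ell_j\ge\eta\ell_{j-1}$ for $0\le j\le j^*$. Every member of ruler $j$ has weight in $(0,\ell_{j-1})$. For $1\le j\le j^*$, every member has weight at least $\eta\ell_{j-1}$. So such a ruler has total weight at least $N\eta\ell_{j-1}\ge\ell_{j-2}$.

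Suppose that $1/2\le G\le R/2$. Step~(3) starts below $G$, and ruler $0$ has total weight at least $0.99R$. So it causes a rejection. If ruler $j-1$ causes a rejection, then $G-X(y)<\ell_{j-2}$ from then on. Hence ruler $j$ causes one too, provided it is completed and $j\le j^*$.

The weight of the output exceeds $G$ by a positive amount that is smaller than the weight of the last rejected member. If the search is in stage $j$ and $i=\min\{j,j^*\}$, this excess is therefore at most
\[
\ell_{i-2}\le\eta^{-2}\ell_i.
\]
(A search that has stopped has $i=j^*$.)

Consider the $s$-th call on this unit, with $s\le2^b$. If $j<j^*$, the $s$ candidates tested so far were all early, so $s\le4JNB/\ell_j$. Otherwise $\ell_i<2^{-b}\le1/s$. In both cases the excess is at most $4JNB\eta^{-2}/s=4b^{34}/s$.

Summing over $s$ and over both units, the total increase is at most $8b^{35}$. By induction, $G$ stays in $[1/2,R/2]$ during the first $2^b$ calls, and each call increases it.
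\end{proof}

\section{The smoothed lower bound}\label{sec:lower}

We first combine the two preceding sections. The resulting statement applies to any small perturbation that is independent of the base weights.

\begin{proposition}\label{prop:robust}
For every large $b$ there are an ergodic one-player graph with $n_0=b^{O(1)}$ vertices, an initial policy, a number $\nu=b^{-O(1)}$, and a random weight vector $\bar r$, such that the following holds for every fixed $\zeta$ with $\|\zeta\|_\infty\le\nu$. With probability $1-O(1/b)$, we have $\|\bar r\|_\infty\le1/2$, and on the weights $\bar r+\zeta$ either there is a tie or Howard's rule makes at least $2^b$ iterations.
\end{proposition}
\begin{proof}
Apply Proposition~\ref{prop:sim} to the program of Section~\ref{sec:program}, and take $\eps=1/(200bn_0^2)$. With probability $1-O(1/b)$, all $|a_i|$ are at most $b$. Then the fine weights are at most $2b\eps=1/(100n_0^2)$. Proposition~\ref{prop:slow} tolerates a perturbation of $\eps/(100n_0^2)$ on each edge. Dividing all weights by $400n_0$ does not change the run, and gives the claim.
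\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:howard}]
\emph{Large noise.} Take the graph of Proposition~\ref{prop:robust}, and replace every edge $e$ by a path of $k=\lceil n_0/\nu^2\rceil$ edges. Give each edge of this path the base weight $\bar r_e$ plus an independent uniform variable in $[-\nu/2,\nu/2]$. The new graph is ergodic and has $b^{O(1)}$ vertices. Choose $b=n^{\Omega(1)}$ so that this number is at most $n$, and pad with vertices that have a single edge to a hub.

Now add the Gaussian noise. Almost surely there is no tie, and distinct cycles have distinct means. Howard's rule runs on the new graph exactly as it does on the old graph with the weights averaged along each path. Indeed, the gains are the same, and differences of biases between old vertices that lead to the same cycle are multiplied by $k$.

The average of the Gaussians along a path has standard deviation at most $k^{-1/2}\le\nu/\sqrt{n_0}$. So, with probability $1-O(n_0^2e^{-n_0/8})$, the averaged weights are $\bar r+\zeta$ with $\|\zeta\|_\infty\le\nu$, and $\zeta$ is independent of $\bar r$. By Proposition~\ref{prop:robust}, the mean-payoff rule makes at least $2^b$ iterations with probability $1-O(1/b)$.

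\emph{Discounting.} Given $\bar r$, the final weights are independent, with densities at most $1/\nu\le n$. Fix a policy and two edges leaving the same vertex.

If the edges lead to different cycles, the first coordinates of their scores differ by a linear form in the weights. Some coefficient of this form has absolute value at least $1/n$. If they lead to the same cycle, the first coordinates agree. The second coordinates then differ by a linear form with a coefficient $\pm1$, since one of the two edges is not in the policy.

There are at most $n^{n+3}$ choices of the policy and the two edges. With probability $1-O(1/n)$, all these forms therefore exceed $2^{-n^2/3}$ in absolute value, and $W\le n$. By \eqref{eq:score}, for every $\gamma\ge1-2^{-n^2}$ the discounted rule then makes the same choices as the mean-payoff rule, at every policy.

\emph{Fixing the base weights.} With probability $1-O(1/b)$ over the base weights and the noise together, the base weights lie in $[-1,1]$ and all these runs have at least $2^b$ iterations. By Fubini's theorem, some fixed base weights in $[-1,1]$ achieve this probability over the noise alone.
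\end{proof}

\section{Conclusion}

On perturbed deterministic games, policy iteration needs only $\tilde O(n^2\phi)$ switches if it follows the discount factor, while Howard's rule can need $2^{n^{\Omega(1)}}$ iterations. We end with some limitations and questions.

\medskip\noindent\textbf{1.} Proposition~\ref{prop:tight} shows that our count of breakpoints is tight up to logarithmic factors. It is not a lower bound for $\Adv$, which can skip breakpoints, or for other algorithms. Is there a natural policy-iteration rule whose smoothed complexity is sublinear in $\phi$?

\medskip\noindent\textbf{2.} The constant $c$ in Theorem~\ref{thm:howard} is small, the out-degrees are large, and the base weights are obtained by averaging. As in the earlier lower bounds, the initial policy is part of the instance. Can one reach $2^{\Omega(n)}$ iterations, or start from a random policy?

\medskip\noindent\textbf{3.} Lemma~\ref{lem:threshold} holds for turn-based stochastic games as well. The proof of \eqref{eq:key} does not, since it uses the fact that a play becomes periodic within $n$ steps. Our results leave the smoothed complexity of stochastic games open.

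\end{document}
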